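\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[round,comma]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GA}{\mathbb{A}}
\newcommand{\GB}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\diam}{\operatorname{diam}}
\newenvironment{proof}{\par\noindent\textbf{Proof} }{\hfill$\Box$\par\medskip}

\title{Affine Embeddings of Self Affine Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E\subset\R^d$ be a strongly separated self affine set whose linear parts commute and are diagonalizable over $\mathbb{C}$. Let $F$ be an arbitrary self affine set, regarded as a subset of its affine hull. We prove that if $F$ embeds affinely into $E$, then the linear parts of $F$ generate a virtually abelian group, and each of their eigenvalues has a power that is an eigenvalue of a product of linear parts of $E$. It is enough to embed a subset of $F$ of positive self affine measure. This is a self affine form of the conjecture of \citet{FHR}, valid in every dimension and with no Diophantine or dimension hypothesis. It yields a Logarithmic Commensurability Theorem for these sets, as asked for by \citet{FW}. The proof shows that stationary limits of renormalized embeddings have zero entropy, and then subtracts such limits one after another to recover the directions that renormalization collapses.
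\end{abstract}

\section{Introduction}

A set $F\subset\R^k$ embeds affinely into $E\subset\R^d$ if $f(F)\subseteq E$ for an injective affine map $f$. When both are Cantor sets built by iterating affine contractions, such an inclusion ought to force arithmetic relations between the two families of contractions. For self similar sets this expectation has two precise forms. One is the Logarithmic Commensurability Theorem of \citet{FW}. It applies to a homogeneous self similar set on the line, with the open set condition and dimension less than $1$, and says that the ratio of any affine self embedding is, up to sign, a rational power of the contraction ratio. The other concerns two different sets.

\begin{Conjecture}[\citealp{FHR}]\label{conj}
Let $F,E\subset\R^d$ be totally disconnected, non-trivial self similar sets with contraction ratios $\alpha_i$ and $\beta_j$. If $F$ embeds affinely into $E$, then every $\alpha_i$ is a product of non-negative rational powers of the $\beta_j$.
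\end{Conjecture}

\citet[Open Question 2]{FW} asked for a version of their theorem for self affine sets, and the question is raised again at the end of \citet{Algom}. Our main result gives self affine versions of both statements. Definitions are collected in Section 2. Throughout,
\[
\Phi=\{\phi_i(x)=A_ix+a_i\}_{i\in I},\qquad \Psi=\{\psi_j(x)=B_jx+b_j\}_{j\in J}
\]
are IFS's on $\R^k$ and $\R^d$, with attractors $F$ and $E$. We write $\GA$ and $\GB$ for the groups generated by the $A_i$ and by the $B_j$. We always assume that $F$ lies in no hyperplane. If $F$ is not a point, this is achieved by restricting $\Phi$ to the affine hull of $F$.

\begin{theorem}\label{main}
Suppose that $\Psi$ satisfies the SSC, and that the $B_j$ commute and are diagonalizable over $\mathbb{C}$. Suppose that $f:\R^k\to\R^d$ is injective and affine, and that $f(F)\subseteq E$, or only that $\mu(f^{-1}E)>0$ for some self affine measure $\mu$ of $\Phi$. Then:
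\begin{enumerate}
\item The group $\GA$ has an abelian subgroup $\GA_0$ of finite index. There are linear maps $g_1,\dots,g_m:\R^k\to\R^d$ with $\bigcap_l\ker g_l=\{0\}$ such that each $g_l(F)$ lies in a translate of $E$, and
\[
g_lA\in\GB g_l\qquad\text{for all }A\in\GA_0,\ 1\le l\le m.
\]
\item If $\alpha$ is an eigenvalue of a non-empty product of the $A_i$, then for some integer $q\ge1$ the number $\alpha^q$ is an eigenvalue of a non-empty product of the $B_j$.
\end{enumerate}
If the $A_i$ commute, the $B_j$ need not be diagonalizable.
\end{theorem}

No separation is required of $\Phi$. The class of targets $E$ includes all strongly separated diagonal carpets and sponges, homogeneous or not. Taking absolute values in part 2 gives Conjecture \ref{conj} whenever $\Psi$ has the SSC and commuting linear parts.

The closest earlier results are the following.
\begin{enumerate}
\item Under separation assumptions, Conjecture \ref{conj} was proved for $E$ of small dimension by \citet{FHR} and \citet{FX}. For homogeneous $E\subset\R$ it was proved by \citet{Algom} when the two dimensions are close, and then by \citet{Shmerkin} and \citet{Wu} without that restriction. \citet{AHW} treated non-homogeneous sets on the line under a Diophantine condition, and \citet{SU} strengthened this to a slicing theorem.
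\item \citet{EKM} studied the similarities that map a strongly separated self similar set in $\R^d$ into itself, or onto a set meeting it in positive measure. \citet{AlgomPlane} studied affine embeddings of planar self similar sets.
\item For targets that are not self similar, the results known to us concern Bedford--McMullen carpets. See \citet{AH}, \citet{AlgomCarpets}, \citet{Xiao} and \citet{HRX}.
\end{enumerate}

We now describe the proof. As in \citet{FHR} and \citet{AHW}, we renormalize the embedding, that is, we study maps $\psi_v^{-1}f\phi_u$ of macroscopic size. The first part of the argument (Steps 1 and 2) concerns stationary limits of these maps along a random word $u$. We show that such a limit has zero entropy. Otherwise many pairs of words would give close but different maps, and their discrepancies could be accumulated at a single scale until they no longer fit inside $E$. The device of collecting discrepancies from blocks of very different lengths at one scale is taken from the recent proof of the exact overlaps conjecture by \citet{OpenAI}; see also \citet{KK}. We use no theorem from those papers.

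The second part (Steps 3 and 4) deals with the difficulty that is special to self affine sets. The limits are usually singular, so they see only some of the eigenvalues. We subtract the limit from the embedding, magnify the remainder until it is visible, take a new limit, and repeat. If some direction were missed by every limit, this would go on forever within a controlled range of scales. Then $E$ would contain much of a sum of many linear images of $F$, which strong separation forbids.

We close with two Corollaries. The first is the Logarithmic Commensurability Theorem in our setting.

\begin{Corollary}\label{LCT}
Suppose that $\Psi$ satisfies the SSC, that the $B_j$ commute and are diagonalizable over $\mathbb{C}$, and that $E$ lies in no hyperplane. Let $g(x)=Gx+t$ be invertible with $g(E)\subseteq E$. Then $G$ and the $B_j$ generate a virtually abelian group. If $B_j=B$ for all $j$, then there are integers $q\ge1$ and $m_1,\dots,m_r\ge0$ such that
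\[
\R^d=\bigoplus_{l=1}^r\ker\,(G^q-B^{m_l}).
\]
\end{Corollary}

More than one summand can occur: let $E$ be the square of the middle third Cantor set and $G=\operatorname{diag}(1/3,1/9)$. The second Corollary is the contrapositive of Theorem \ref{main}.

\begin{Corollary}
Let $\Psi$ be as in Theorem \ref{main}. Suppose that $\GA$ is not virtually abelian, or that some eigenvalue of some $A_i$ has no positive power that is an eigenvalue of a product of the $B_j$. Then $\mu(f^{-1}E)=0$ for every self affine measure $\mu$ of $\Phi$ and every injective affine map $f$.
\end{Corollary}

\section{Preliminaries}

\subsection{Self affine sets}

An IFS is a finite family of at least two invertible affine contractions of Euclidean space. The attractor of $\Phi$ is the non-empty compact set with $F=\bigcup_i\phi_i(F)$. For a word $u=i_1\dots i_n$ we write $\phi_u=\phi_{i_1}\circ\dots\circ\phi_{i_n}$ and $A_u=A_{i_1}\cdots A_{i_n}$, and similarly $\psi_v$ and $B_v$. The linear part of an affine map $\gamma$ is $D\gamma$. The \emph{type} of a word records how often each letter occurs in it. The number of types of length at most $n$ is polynomial in $n$. We assume from now on that the $B_j$ commute, so $B_v$ depends only on the type of $v$.

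For $\xi=\xi_0\xi_1\dots$ with letters in $I$, let $z_s=z_s(\xi)=\lim_n\phi_{\xi_s\dots\xi_n}(0)\in F$. Fix a positive probability vector $p$ on $I$. A \emph{random word} has independent letters of law $p$. The self affine measure $\mu$ is the law of $z_0(\xi)$ for an infinite random word $\xi$. Its support is $F$.

We also assume from now on that $\Psi$ satisfies the strong separation condition (SSC):
\[
\kappa=\min_{j\ne j'}\operatorname{dist}(\psi_j(E),\psi_{j'}(E))>0.
\]
Every point of $E$ then has a unique coding. Let $T:E\to E$ equal $\psi_j^{-1}$ on $\psi_j(E)$. Since each $B_j^{-1}$ expands, induction on the prefixes of $v$ gives
\begin{equation}\label{follow}
x\in\psi_v(E),\quad x'\in E,\quad |B_v^{-1}(x'-x)|<\kappa\qquad\Longrightarrow\qquad x'\in\psi_v(E).
\end{equation}

After translating and rescaling, $0\in F$ and $\diam F\le1$. Let $\K$ be the countable field generated by the coefficients of $\Phi$ and $\Psi$. Fix $\lambda<1<\Lambda$ such that all $A_i,B_j$ have norm at most $\lambda$ and their inverses have norm at most $\Lambda$. Fix $\rho>0$ such that $\Lambda\rho<\kappa/2$ and $\rho$ is not the norm of any matrix with entries in $\K$. A linear map $h:\R^k\to\R^d$ is \emph{normalized} if $\rho\le\|h\|\le\Lambda\rho$.

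The letters $c,C$ denote positive constants that may change from line to line. If $u$ is non-empty and both $h$ and $B_v^{-1}hA_u$ are normalized, then
\begin{equation}\label{lengths}
|u|/C-C\le|v|\le C|u|.
\end{equation}

\begin{Lemma}\label{hyper}
For every hyperplane $V$ and a random word $u$ of length $n$, the probability that $\phi_u(F)$ meets $V$ is at most $C2^{-cn}$. Moreover, $\mu\{z:|\ell(z)|<\epsilon\|\ell\|\}\to0$ as $\epsilon\to0$, uniformly over affine functions $\ell:\R^k\to\mathbb{C}$, where $\|\ell\|=\sup_{|z|\le1}|\ell(z)|$.
\end{Lemma}
\begin{proof}
The set $F$ contains $k+1$ affinely independent points, and no hyperplane passes very close to all of them. So there is $m$ such that every hyperplane misses some $\phi_w(F)$ with $|w|=m$. Applying this repeatedly to preimages of $V$ proves the first assertion. In particular hyperplanes are $\mu$-null. The second assertion follows by compactness of $\{\ell:\|\ell\|=1\}$.
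\end{proof}

\begin{Lemma}\label{sums}
There are $r\in\mathbb{N}$ and $c_0,C>0$ with the following property. Let $h_1,\dots,h_r$ be normalized, let $b\in\R^d$, and let $u_1,\dots,u_r$ be independent random words of length $n$. Then $b+\sum_ih_i\phi_{u_i}(F)$ meets $E$ with probability at most $C2^{-c_0n}$.
\end{Lemma}
\begin{proof}
We first show that for large $r$ there is no inclusion $b+\sum_{i\le r}h_i(F)\subseteq E$ with all $h_i\ne0$. Suppose there is one. Then $b\in E$. Take a prefix $v$ of its coding so long that $\|B_v^{-1}h_i\|\ge\rho$ for all $i$. Choose words $w_i$ such that $0\in\phi_{w_i}(F)$ and $B_v^{-1}h_iA_{w_i}$ is normalized. As $F$ lies in no hyperplane, there are $x_i\in\phi_{w_i}(F)$ for which $e_i=B_v^{-1}h_ix_i$ satisfies $c\le|e_i|<\kappa$. Adding one term at a time, \eqref{follow} shows that $b+\sum_{i\in P}h_ix_i\in\psi_v(E)$ for every set of indices $P$. Hence $|\sum_{i\in P}e_i|\le\diam E$ for every $P$. Taking those $e_i$ whose largest coordinate has a given position and sign, we get a bound on $r$.

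Fix a larger $r$. Since $E$ is closed, compactness now gives $m$ with this property: for all $b'$ and all $h_i'$ with $\rho/(\Lambda r)\le\|h_i'\|\le\rho/r$, there are words $w_i'$ of length $m$ such that $b'+\sum h_i'\phi_{w_i'}(F)$ misses $E$.

We reveal the letters of the $u_i$ gradually. We keep prefixes $w_i$ of $u_i$ and a word $v$, all initially empty, such that the intersection of $X=b+\sum h_i\phi_{w_i}(F)$ with $E$ lies in $\psi_v(E)$. Put $h_i'=B_v^{-1}h_iA_{w_i}$. If some $\|h_i'\|$ exceeds $\rho/r$, reveal the next letter of that $u_i$. Otherwise $\psi_v^{-1}(X)$ has diameter less than $\kappa$. If it misses $E$ we stop. If not, it meets exactly one $\psi_j(E)$, and we append $j$ to $v$.

Just before each extension of $v$, all the $\|h_i'\|$ lie in $[\rho/(\Lambda r),\rho/r]$. So with conditional probability at least $(\min_ip_i)^{rm}$, the next $m$ letters of the words make $X$ miss $E$. These letters are revealed within a bounded number of further extensions. Only boundedly many letters are revealed between extensions, so words of length $n$ allow at least $cn-C$ successive trials of this kind. The Lemma follows.
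\end{proof}

\subsection{Entropy and weak limits}

We write $H(X\mid Y)$ for conditional Shannon entropy, in base $2$, and $H(p)$ for the entropy of $p$. Suppose that $(X_N,Y_N)\to(X,Y)$ in law, where $Y_N$ takes values in a compact metric space and $X_N$ in a countable discrete set. Suppose that, given $Y_N$, the variable $X_N$ has a bounded number of possible values. Then
\begin{equation}\label{usc}
\limsup_NH(X_N\mid Y_N)\le H(X\mid Y).
\end{equation}
For a finite alphabet this holds because $H(X\mid Y)$ is the infimum of $\mathbb{E}[-\log\pi_Y(X)]$ over continuous families $\pi_y$ of positive probability vectors. The general case follows by merging all but finitely many values into one.

If $X$ takes at most $K$ values and $\mathbb{P}(Y\ne Y')\le\epsilon$, then conditioning on whether $Y=Y'$ gives
\begin{equation}\label{swap}
H(X\mid Y)\le H(X\mid Y')+1+\epsilon\log K.
\end{equation}

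We call a sequence of random matrices \emph{tight} if for every $\epsilon>0$ some finite set contains them with probability at least $1-\epsilon$ for all large $N$. If the difference of two tight sequences tends to $0$ in probability, they are equal with probability tending to $1$.

\section{Proof of Theorem \ref{main} and Corollary \ref{LCT}}

\textbf{Proof of Theorem \ref{main}} We assume that the $B_j$ are diagonalizable over $\mathbb{C}$ or that the $A_i$ commute.

\medskip
\noindent\textbf{Step 1} We begin with the limit objects. A \emph{stream} is a stationary process $(\xi_s,\gamma_s,v_s)_{s\ge0}$, where $\xi_s\in I$, $\gamma_s:\R^k\to\R^d$ is affine, and $v_s$ is a possibly empty word over $J$, such that:
\begin{itemize}
\item[(S1)] Almost surely $D\gamma_s$ is normalized, $\gamma_s(F)\subseteq E$, and $\gamma_s\phi_{\xi_s}=\psi_{v_s}\gamma_{s+1}$.
\item[(S2)] The letter $\xi_s$ has law $p$ and is independent of $\big(\gamma_0,(\xi_t,v_t)_{t<s}\big)$.
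\end{itemize}
By \eqref{lengths}, $\gamma_n$ has finitely many possible values given $\gamma_0$.

\begin{Proposition}\label{zero}
Every stream satisfies $H(\gamma_n\mid\gamma_0)=o(n)$.
\end{Proposition}
\begin{proof}
The sequence is subadditive. So if the claim fails, there is $\theta>0$ with $H(\gamma_n\mid\gamma_0)\ge\theta n$ for all $n$. Constants below may depend on $\theta$, but not on $n$. The point $y=\gamma_0(z_0)$ has coding $v_0v_1\dots$. Put $t(s)=|v_0\dots v_{s-1}|$.

\emph{Alternatives to a block.} Consider a block $Q=[s,s+n)$ with $n$ large. Write $u=\xi_s\dots\xi_{s+n-1}$, $v=v_s\dots v_{s+n-1}$, $\gamma=\gamma_{s+n}$ and $z=z_{s+n}$. The possible maps $\gamma$ form a bounded set, which we partition into $O(2^{\theta n/2})$ cells of diameter at most $2^{-cn}$. Condition on $\gamma_s$, on the types of $u$ and $v$, and on the cell of $\gamma$. The conditional entropy of $\gamma$ is still at least $\theta n/3$. Let $Y_1$ be the finite set of values of $\gamma$ that have positive conditional probability. Every $\gamma'\in Y_1$ satisfies
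\begin{equation}\label{alt}
\gamma'(F)\subseteq E,\qquad\gamma_s\phi_{u'}=\psi_{v'}\gamma'
\end{equation}
for some words $u',v'$ of the same types as $u,v$.

For a finite set $Y$ of at least two affine maps, let $Y^0\subseteq Y$ be the vertex set of a simplex of maximal volume in the affine hull of $Y$. By maximality, points of $Y$ have barycentric coordinates in $[-1,1]$ with respect to $Y^0$. Therefore $\diam Y\le C\diam Y^0$ for every seminorm. Cutting the range of these coordinates into short intervals, we split $Y$ into at most $C$ parts, each of diameter at most $\frac12\diam Y$ for every seminorm.

Apply this splitting repeatedly, starting from $Y_1$. The parts containing $\gamma$ form a chain $Y_1\supset\dots\supset Y_{a+1}=\{\gamma\}$. By the chain rule $\theta n/3\le(\log C)\,\mathbb{E}a$, so $\mathbb{E}a\ge cn$. For $i\le a$ put $\mathcal{D}_i=\{\gamma'-\gamma:\gamma'\in Y_i^0\}$. For every seminorm $P$,
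\begin{equation}\label{decay}
\max_{\mathcal{D}_{i'}}P\le C2^{i-i'}\max_{\mathcal{D}_i}P\qquad(i\le i'\le a).
\end{equation}

Call $i$ \emph{stable} if every non-zero $\delta\in\mathcal{D}_i$ satisfies $\delta(z)\ne0$ and
\begin{equation}\label{stable}
|B_w^{-1}(\delta(z')-\delta(z))|\le C_1|z'-z|\,|B_w^{-1}\delta(z)|
\end{equation}
for all words $w$ and all $z'\in F$. If the $A_i$ commute, the maps $\delta$ are constant by \eqref{alt}, and every index is stable. Otherwise write $\delta$ in a common eigenbasis of the $B_j$. If every coordinate $\ell$ of $\delta$ satisfies $|\ell(z)|\ge\epsilon\|\ell\|$, then $\delta(z)\neq0$ and \eqref{stable} holds with $C_1=C/\epsilon$. By (S2), $z$ has law $\mu$ and is independent of the sets $\mathcal{D}_i$, which have bounded size. So by Lemma \ref{hyper} we can fix $C_1$, independently of $n$, so that each index is stable with conditional probability at least $1/2$.

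For $\tau\ge t(s+n)$, let $w$ be the part of the coding of $y$ in positions $[t(s+n),\tau)$. The \emph{due time} of a stable index $i$ is the least $\tau$ for which $\max_{\delta\in\mathcal{D}_i}|B_w^{-1}\delta(z)|\ge\rho$, and its \emph{delay} is the corresponding $|w|$. The delay is finite. It is at least $cn$, because $Y_1$ lies in one cell. At the due time the maximum is at most $\Lambda\rho$, so by \eqref{decay} at most $C$ indices share a due time. Hence there is $L(n)<\infty$ such that the expected number of distinct due times of $Q$ with delay in $[cn,L(n)]$ is at least $cn$. From now on we count only these due times.

\emph{Many blocks with one due time.} Choose large lengths $n_1<\dots<n_q$ such that $C_1\lambda^{n_1}\Lambda\le1/4$ and $cn_{l'}>L(n_l)+Cn_l$ for $l<l'$. Let $K$ be a large common multiple of them. For each $l$, cut $[0,K)$ into blocks of length $n_l$. The expected number of pairs (block, due time) is at least $cqK$, and all due times lie in $[0,CK]$. So with positive probability some $\tau$ is a due time of at least $cq$ blocks. Fix such an outcome.

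These blocks are pairwise disjoint. This is clear for blocks of equal length. If $l<l'$, a block of length $n_l$ due at $\tau$ starts at some $s$ with $t(s)\ge\tau-L(n_l)-Cn_l$. A block of length $n_{l'}$ due at $\tau$ ends at some $s'$ with $t(s')\le\tau-cn_{l'}<t(s)$, so $s'<s$.

Each of the blocks comes with words $u',v'$ and a map $\gamma'$ as in \eqref{alt}, such that $\delta=\gamma'-\gamma$ satisfies \eqref{stable} and $e=B_w^{-1}\delta(z)$ has norm in $[\rho,\Lambda\rho]$. Discard every second block and apply the pigeonhole principle. We obtain blocks $Q_1<\dots<Q_m$, with $m\ge cq$ and gaps at least $n_1$, whose vectors satisfy $|e_i-e_1|\le\rho/4$.

\emph{Adding the discrepancies.} Let $\xi^i$ be obtained from $\xi$ by substituting the words $u'$ on $Q_i,\dots,Q_m$, and let $y^i=\gamma_0(z_0(\xi^i))\in E$. Thus $y^{m+1}=y$. We show by downward induction that the first $\tau$ letters of the codings of $y^i$ and $y$ have the same type, and that
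\begin{equation}\label{increment}
|T^\tau y^i-T^\tau y^{i+1}-e_i|\le\rho/4.
\end{equation}
Use the notation above for $Q_i=[s,s+n)$, and put $z'=z_{s+n}(\xi^{i+1})$. Then $|z'-z|\le\lambda^{n_1}$, and
\[
y^{i+1}=\psi_{v_0\dots v_{s-1}}\psi_v\gamma(z'),\qquad y^i=\psi_{v_0\dots v_{s-1}}\psi_{v'}\gamma'(z').
\]
By induction, the first $|w|$ letters of the coding of $\gamma(z')$ have the type of $w$. By \eqref{stable}, $B_w^{-1}\delta(z')$ is within $\rho/4$ of $e_i$, so its norm is less than $\kappa$. By \eqref{follow}, the coding of $\gamma'(z')$ begins with the same $|w|$ letters. Both assertions follow.

Summing \eqref{increment} gives $\diam E\ge m\rho/2$. This is false for large $q$.
\end{proof}

\noindent\textbf{Step 2} We next turn zero entropy into algebraic information. Call a linear map $g$ an \emph{atom} if $\mathbb{P}(D\gamma_0=g)>0$ for some stream.

\begin{Proposition}\label{atoms}
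In every stream, $D\gamma_0$ almost surely has entries in $\K$, and so is almost surely an atom. Every atom $g$ has the following properties.
\begin{enumerate}
\item A translate of $g(F)$ lies in $E$.
\item There are non-empty words $u,v$ with $gA_u=B_vg$.
\item The subgroup $\{A\in\GA:gA\in\GB g\}$ has finite index in $\GA$.
\item For every $i\in I$ there is a word $v$ such that $B_v^{-1}gA_i$ is an atom.
\end{enumerate}
\end{Proposition}
\begin{proof}
Put $u=\xi_0\dots\xi_{n-1}$ and $v=v_0\dots v_{n-1}$, and let $X_n$ be the pair formed by $\gamma_n$ and the type of $v$. By Proposition \ref{zero},
\begin{equation}\label{Xn}
H(X_n\mid\gamma_0)=o(n).
\end{equation}
If $(u,v)$ and $(u',v')$ give the same $X_n$ from the same $\gamma_0$, then
\[
D\gamma_0\big(\phi_u(0)-\phi_{u'}(0)\big)=\psi_v(0)-\psi_{v'}(0)\in\K^d.
\]
Suppose that $D\gamma_0$ has an entry outside $\K$. Then the points $\phi_u(0)\in\K^k$ that give any one value of $X_n$ lie in a hyperplane. By (S2) and Lemma \ref{hyper}, every value of $X_n$ has conditional probability at most $C2^{-cn}$. By \eqref{Xn}, the set of such $\gamma_0$ is null.

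Properties 1 and 4 follow from (S1), (S2) and stationarity. Property 2 follows from Poincar\'e recurrence for the event $D\gamma_0=g$; here $v$ is non-empty because $\|gA_u\|<\|g\|$.

For property 3, let $\GA$ act on the right on the sets $\GB h$. The law $\pi$ of $\GB D\gamma_0$ is purely atomic and satisfies $\pi(x)=\sum_ip_i\pi(xA_i^{-1})$. The points of largest mass therefore form a finite set invariant under each $A_i^{-1}$, hence under $\GA$. Removing this set and repeating, we see that every point of positive mass has a finite orbit.
\end{proof}

Let $W\subseteq\R^k$ be the common kernel of all atoms. By property 4 it is invariant under every $A_i$. Steps 3 and 4 prove the following statement.

\begin{Proposition}\label{kernel}
If $f:\R^k\to\R^d$ is affine and $\mu(f^{-1}E)>0$, then $Df$ vanishes on $W$.
\end{Proposition}

\noindent\textbf{Step 3} Suppose that $Df|_W\ne0$. We construct an infinite sequence of remainders of $f$.

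Let $\xi$ be an infinite random word conditioned on $f(z_0)\in E$. Let $\omega$ be the coding of $f(z_0)$, and put
\[
y_t=T^tf(z_0),\qquad B(t)=B_{\omega_0\dots\omega_{t-1}}.
\]
Let $N$ be large, and let $s$ be uniform in $[N,2N)$ and independent of $\xi$. We write ``whp'' for ``with probability tending to $1$ as $N\to\infty$'', and we pass freely to subsequences of $N$.

For fixed $n$, put $u=\xi_s\dots\xi_{s+n-1}$. Let $\mathcal{O}_n$ consist of $s$ and the letters of $\xi$ outside $[s,s+n)$. The event $f(z_0)\in E$ can be approximated by events depending on finitely many letters. Hence $u$ converges in law to a random word, and
\begin{equation}\label{free}
H(u\mid\mathcal{O}_n)\to nH(p)\qquad(N\to\infty).
\end{equation}

Enumerate the set $\mathcal{Q}$ of non-zero $d\times k$ matrices over $\K$ that vanish on $W$. It contains all atoms and is invariant under left multiplication by $\GB$. Put $R_0(s)=Df\,A_{\xi_0\dots\xi_{s-1}}$. Given $R_j(s)$, define
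\begin{gather*}
\tau_j(s)=\min\{t:\|B(t)^{-1}R_j(s)\|\ge\rho\},\qquad h_j(s)=B(\tau_j(s))^{-1}R_j(s),\\
\Gamma_j(s):\ z\mapsto y_{\tau_j(s)}+h_j(s)(z-z_s).
\end{gather*}
Let $\epsilon_j=\epsilon_j(N)\in(0,\rho)$ be a tolerance, chosen below. Let $g_j(s)$ be the first element of $\mathcal{Q}$ within $\epsilon_j$ of $h_j(s)$, or $0$ if there is none. Put
\[
R_{j+1}(s)=R_j(s)-B(\tau_j(s))\,g_j(s).
\]
All the $R_j(s)$ agree with $R_0(s)$ on $W$, so their norms are at least $c\Lambda^{-s}$. Thus the definitions make sense, $h_j(s)$ is normalized, and
\begin{equation}\label{horizon}
\tau_0(s)\le\tau_1(s)\le\dots\le CN.
\end{equation}

\begin{Lemma}\label{rounds}
The tolerances $\epsilon_j\to0$ can be chosen so that the following hold for every $j$.
\begin{itemize}
\item[(a)] Whp, $R_j(s+1)=R_j(s)A_{\xi_s}$.
\item[(b)] For each $n$ there is a discrete function $S_{j,n}$ of $(s,\xi)$ such that
\[
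\limsup_NH(S_{j,n}\mid\mathcal{O}_n)=o(n),
\]
with the following property. Suppose that $(s,\xi)$ and $(s,\xi')$ have the same $\mathcal{O}_n$ and $S_{j,n}$. Then they have the same $R_j(s)$, $\tau_j(s)$ and $\Gamma_j(s)$. The prefixes of length $\tau_j(s)$ of $\omega$ and $\omega'$ have the same type and the same last letter, and differ in at most $Cjn$ places. Finally,
\[
(R_0(s)-R_j(s))(A_{u'}-A_u)=0.
\]
\item[(c)] The matrix $g_j(s)$ is tight, and for each fixed $K$, whp $\|h_j(s)-g_j(s)\|\le\epsilon_j^K$.
\end{itemize}
\end{Lemma}
\begin{proof}
For $j=0$, (a) is clear, and (b) holds with constant $S_{0,n}$ by \eqref{follow}. We assume (a) and (b) for $j$. We prove (c) for $j$, and then (a) and (b) for $j+1$.

\emph{The limit is a stream.} Let $v(s)$ be the part of $\omega$ in positions $[\tau_j(s),\tau_j(s+1))$. By (a), whp it has bounded length and $\Gamma_j(s)\phi_{\xi_s}=\psi_{v(s)}\Gamma_j(s+1)$. Along a subsequence, the process $(\xi_{s+i},\Gamma_j(s+i),v(s+i))_{i\ge0}$ converges in law to a stationary process $(\tilde\xi_i,\gamma_i,v_i)_{i\ge0}$.

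Fix $n$. For $i\le n$, whp $v(s)\dots v(s+i-1)$ equals a fixed function of $\Gamma_j(s)$ and $w=\xi_s\dots\xi_{s+i-1}$. Indeed, take any point of $E\cap\Gamma_j(s)\phi_w(F)$, and the shortest prefix $v$ of its coding with $\|B_v^{-1}h_j(s)A_w\|\ge\rho$. By \eqref{follow} this word does not depend on the point. Also, $\Gamma_j(s)$ is a function of $(\mathcal{O}_n,S_{j,n})$. So \eqref{usc}, the chain rule, \eqref{free} and (b) give
\[
\sum_{i<n}H\big(\tilde\xi_i\mid\gamma_0,(\tilde\xi_t,v_t)_{t<i}\big)\ge\limsup_NH(u\mid\mathcal{O}_n,S_{j,n})\ge nH(p)-o(n).
\]
The terms on the left are at most $H(p)$, and by stationarity they do not increase with $i$. Hence they all equal $H(p)$, which is (S2). Almost surely $\gamma_0(z_0(\tilde\xi))\in E$, since $E$ is closed. As $z_0(\tilde\xi)$ has law $\mu$ and is independent of $\gamma_0$, we get $\gamma_0(F)\subseteq E$. So the limit is a stream.

\emph{Proof of (c) and (a).} Couple the processes with their limit so that they converge in probability. By Proposition \ref{atoms}, $D\gamma_0\in\mathcal{Q}$ almost surely. Let $\epsilon_j\to0$ so slowly that for each $K$, whp $\|h_j(s)-D\gamma_0\|\le\epsilon_j^K$. Every element of $\mathcal{Q}$ has positive distance from its finitely many predecessors. So whp $g_j(s)=D\gamma_0$, proving (c).

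The laws of $s$ and $s+1$ are asymptotically equal, so $g_j(s+1)$ is tight and its distance from $D\gamma_1$ tends to $0$. Hence whp $g_j(s+1)=D\gamma_1=B_{v(s)}^{-1}g_j(s)A_{\xi_s}$. This gives (a) for $j+1$.

\emph{Proof of (b).} Let $v$ be the part of $\omega$ in positions $[\tau_j(s),\tau_j(s+n))$, and let $g=g_j(s)$. Whp $g\ne0$, $|v|\le Cn$ and $\epsilon_j\Lambda^{|v|}<\rho$. In that case let $U$ be the pair formed by the type of $v$ and the affine map $\psi_v^{-1}g\phi_u$. Otherwise let $U=u$. Put $S_{j+1,n}=(S_{j,n},U)$.

In the limit, the second component of $U$ is $\gamma_n-B_v^{-1}\gamma_0(0)$, so $U$ is a function of $\gamma_0$ and $X_n$. By \eqref{usc} and \eqref{Xn}, $\limsup_NH(U\mid\Gamma_j(s))=o(n)$. This gives the entropy bound.

Let $\xi\ne\xi'$ share $\mathcal{O}_n$ and $S_{j+1,n}$. Then $U$ is of the first kind. The two sequences share $\Gamma_j(s)$, $g$ and $B(\tau_j(s))$, hence $R_{j+1}(s)$. They also share $t=\tau_j(s)+|v|$ and $B(t)$. We have
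\[
y_t=B_v^{-1}\big(\Gamma_j(s)(0)\big)+(\psi_v^{-1}g\phi_u)(z_{s+n})+B(t)^{-1}R_{j+1}(s)z_s,
\]
and the first two terms are the same for $\xi'$. Hence
\[
y_t'-y_t=B(t)^{-1}R_{j+1}(s)(z_s'-z_s).
\]
Since $\|B(t)^{-1}R_{j+1}(s)\|\le\epsilon_j\Lambda^{|v|}<\rho$, we have $\tau_{j+1}(s)>t$. By \eqref{follow}, $\omega$ and $\omega'$ agree on $[t,\tau_{j+1}(s))$. It follows that $\tau_{j+1}(s)$ and $\Gamma_{j+1}(s)$ are shared, and the assertions about prefixes hold. Comparing linear parts in $U$ gives $gA_u=gA_{u'}$, which proves the last assertion.
\end{proof}

When $g_j(s)\neq0$ we have $\rho\le\Lambda^{\tau_{j+1}(s)-\tau_j(s)}\|h_j(s)-g_j(s)\|$. So by (c), whp
\begin{equation}\label{gap}
\lambda^{\tau_{j+1}(s)-\tau_j(s)}\le\epsilon_j^2.
\end{equation}

\noindent\textbf{Step 4} We show that $E$ has no room for all these remainders. Let $r$ and $c_0$ be as in Lemma \ref{sums}. We fix a large $M$, then a large $n$, and then let $N\to\infty$. The constants $C$ do not depend on $M$ or $n$.

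A \emph{source} is a pair $\sigma=(s,j)$ with $N\le s<2N$ and $0\le j<M$. Given $\xi$, write
\[
\tau(\sigma)=\tau_j(s),\quad h(\sigma)=h_j(s),\quad z(\sigma)=z_s,\quad u(\sigma)=\xi_s\dots\xi_{s+n-1}.
\]
Let $\sigma_1=(s_1,j_1)$ be a uniform source, independent of $\xi$. Let $\xi'$ be a conditionally independent copy of $\xi$, given $\sigma_1$ and the values of $\mathcal{O}_n$ and $S_{j_1,n}$ at $s_1$. Primes denote quantities computed from $\xi'$. Put $\tau=\tau(\sigma_1)=\tau'(\sigma_1)$ and
\[
\Sigma=\{\sigma:\tau(\sigma)=\tau\},\qquad\Sigma'=\{\sigma:\tau'(\sigma)=\tau\}.
\]
There are $MN$ sources, and by \eqref{horizon} their times take at most $CN$ values. Therefore
\begin{equation}\label{load}
\mathbb{E}\,|\Sigma|^{-1}\le C/M.
\end{equation}

\begin{Lemma}\label{robust}
Let $\sigma=(s,j)$ be uniform in $\Sigma$. With probability at least $1-C/M-o(1)$ we have $\sigma\in\Sigma'$, $u'(\sigma)=u(\sigma)$, $h'(\sigma)=h(\sigma)+o(1)$ and $z'(\sigma)=z(\sigma)+o(1)$.
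\end{Lemma}
\begin{proof}
The pair $(\sigma,\xi)$ has the same law as $(\sigma_1,\xi)$, so Lemma \ref{rounds} applies to both.

Fix $L$. By (a), \eqref{lengths} and \eqref{gap}, whp every source of $\Sigma$ whose position is within $L$ of $s_1$ has second coordinate $j_1$ and position within $C$ of $s_1$. This remains true if $L=L(N)\to\infty$ slowly enough. By \eqref{load}, after discarding an event of probability $C/M+o(1)$ we may assume that $|s-s_1|>L(N)$. The claims about $u(\sigma)$ and $z(\sigma)$ are then clear.

Put $\Delta=R_0'(s)-R_0(s)$. If $s<s_1$ then $\Delta=0$. Otherwise let $w=\xi_{s_1+n}\dots\xi_{s-1}$. The last assertion of (b) gives
\[
\Delta=R_{j_1}(s_1)\big(A_{u'(\sigma_1)}-A_{u(\sigma_1)}\big)A_w.
\]
In both cases
\begin{equation}\label{small}
\|B(t)^{-1}\Delta\|\le o(1)\,\lambda^{\tau-t}\qquad(t\le\tau).
\end{equation}
Also by (b), for $t\le\tau$ the matrix $B'(t)^{-1}B(t)$ lies in a finite subset of $\GB$ independent of $N$. It is the identity for $t=\tau-1$ and $t=\tau$.

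We claim that whp $R_i'(s)=R_i(s)+\Delta$ for all $i\le j$. Suppose this holds for some $i<j$, and put $t=\tau_i(s)$ and $t'=\tau_i'(s)$. Since $\tau\ge\tau_{i+1}(s)$, it follows from (c), \eqref{gap} and \eqref{small} that whp
\[
\|B(t)^{-1}R_i'(s)-g_i(s)\|\le2\epsilon_i^2.
\]
Thus $\|B'(t)^{-1}R_i'(s)\|$ is bounded above and below, independently of $N$. So $|t'-t|$ is bounded, and $\hat B=B'(t')^{-1}B(t)$ lies in a finite set independent of $N$. The matrix $h_i'(s)$ is within $O(\epsilon_i^2)$ of $\hat Bg_i(s)$, which is a tight element of $\mathcal{Q}$. Hence whp the rule defining $g_i'(s)$ selects $\hat Bg_i(s)$. This says that $B'(t')g_i'(s)=B(t)g_i(s)$, and proves the claim for $i+1$.

It follows that $B'(t)^{-1}R_j'(s)=B(t)^{-1}R_j(s)+o(1)$ for $t=\tau-1,\tau$. By (c), the matrices on the right are within $o(1)$ of tight matrices over $\K$. By the choice of $\rho$, none of the latter has norm $\rho$. So whp $\tau_j'(s)=\tau$ and $h_j'(s)=h_j(s)+o(1)$.
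\end{proof}

The Lemma gives $\mathbb{E}\big[|\Sigma\setminus\Sigma'|/|\Sigma|\big]\le C/M+o(1)$. Since $\xi$ and $\xi'$ are exchangeable given $\sigma_1$, the same holds with $\Sigma$ and $\Sigma'$ interchanged. So the uniform distributions on these two sets are at expected total variation distance at most $C/M+o(1)$. Given $(\sigma_1,\xi,\xi')$, choose independent pairs $(\sigma_i,\sigma_i')$, $2\le i\le r$, from an optimal coupling of the two distributions. Put $\sigma_1'=\sigma_1$.

Then $(\sigma_1,\dots,\sigma_r,\xi)$ and $(\sigma_1',\dots,\sigma_r',\xi')$ have the same law, and this law is symmetric in the $r$ sources. Define
\[
u_i=u(\sigma_i),\qquad b=y_\tau-\sum_{i=1}^rh(\sigma_i)z(\sigma_i),\qquad Z=(b,h(\sigma_1),\dots,h(\sigma_r)),
\]
and define $u_i'$ and $Z'$ in the same way from the primed tuple. By (b), the vector
\[
y_\tau-h(\sigma_1)z(\sigma_1)=\Gamma_{j_1}(s_1)(0)
\]
is the same for $\xi$ and $\xi'$. So by Lemma \ref{robust}, with probability at least $1-Cr/M-o(1)$ we have $Z'=Z+o(1)$ and $u_i'=u_i$ for all $i\ge2$.

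Given $(\sigma_1,\xi)$, the sources $\sigma_2,\dots,\sigma_r$ are independent of $\xi'$. Hence
\[
H(u_1'\mid Z,u_2,\dots,u_r)\ge H(u_1'\mid\sigma_1,\xi)=H(u_1\mid\sigma_1,\mathcal{O}_n,S_{j_1,n}).
\]
Pass to a joint limit in law of $Z,Z'$ and the $u_i,u_i'$, keeping the notation. By \eqref{usc}, \eqref{free} and (b), the limit satisfies $H(u_1'\mid Z,u_2,\dots,u_r)\ge nH(p)-o(n)$. Moreover, $(Z,u_2,\dots,u_r)=(Z',u_2',\dots,u_r')$ with probability at least $1-Cr/M$. So by \eqref{swap} and equality of the two laws,
\[
H(u_1\mid Z,u_2,\dots,u_r)\ge nH(p)-Crn/M-o(n).
\]
By symmetry the same holds for each $u_i$, and the chain rule gives
\begin{equation}\label{lower}
H(u_1,\dots,u_r\mid Z)\ge rnH(p)-Cr^2n/M-o(n).
\end{equation}

On the other hand, write $Z=(b,h_1,\dots,h_r)$. The set $b+\sum h_i\phi_{u_i}(F)$ meets $E$, because it contained $y_\tau$ before the limit and the condition is closed. By Lemma \ref{sums}, given $Z$ the tuple $(u_i)$ lies in a set that has probability at most $C2^{-c_0n}$ for independent random words. Each $u_i$ separately is a random word. Writing $p_u$ for the probability of $u$, Jensen's inequality gives
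\[
H(u_1,\dots,u_r\mid Z)\le\mathbb{E}\Big[-\sum_i\log p_{u_i}\Big]+\log(C2^{-c_0n})=rnH(p)-c_0n+O(1).
\]
This contradicts \eqref{lower} when $Cr^2/M<c_0/2$ and $n$ is large. Proposition \ref{kernel} is proved.

\medskip
\noindent\textbf{Step 5} We deduce the Theorem. As $f$ is injective, Proposition \ref{kernel} gives $W=\{0\}$. Choose atoms $g_1,\dots,g_m$ with trivial common kernel. Let $\GA_0$ be the intersection of their subgroups from Proposition \ref{atoms}(3). It has finite index. For $A,A'\in\GA_0$, commutativity of $\GB$ gives $g_lAA'=g_lA'A$ for all $l$, so $AA'=A'A$. This proves part 1.

For part 2, let $\alpha$ be an eigenvalue of $A_u$. Replacing $u$ by a power, we may assume $A_u\in\GA_0$. Choose words $w_0,\dots,w_k$ whose cylinders lie very close to $k+1$ affinely independent points of $F$. Replace them by powers so that every $A_{w_l}\in\GA_0$. Let $w_l^*$ be the cyclic permutation of $w_0\dots w_k$ that begins with $w_l$. The maps $\phi_{w_l^*}$ have a common linear part $A'\in\GA_0$ and affinely independent translation parts.

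For $n\ge1$, the IFS $\Phi_n=\{\phi_u^n\phi_{w_l^*}\}_{l=0}^k$ has the single linear part $A_u^nA'$. Its attractor is a subset of $F$ lying in no hyperplane. Apply Proposition \ref{kernel} to $\Phi_n$ and to suitable translates of $g_1,\dots,g_m$. It shows that the atoms of $\Phi_n$ have trivial common kernel.

Take $0\ne x\in\mathbb{C}^k$ with $A_ux=\alpha x$ and $A'x=\alpha'x$. Some atom $g$ of $\Phi_n$ has $gx\ne0$. By Proposition \ref{atoms}(2), $g(A_u^nA')^q=B_vg$ for some $q\ge1$ and some $v$. So $(\alpha^n\alpha')^q$ is an eigenvalue of $B_v$.

Triangularize the $B_j$ simultaneously, with diagonal entries $\beta_{l,j}$, $1\le l\le d$. Write $[\cdot]$ for classes in the rational vector space $\mathbb{C}^*\otimes\mathbb{Q}$. We have shown that for some $l$ and infinitely many $n$,
\[
[\alpha]+\tfrac1n[\alpha']\in\sum_{j\in J}\mathbb{Q}_{\ge0}[\beta_{l,j}].
\]
In the finite dimensional span of these classes, the cone on the right is defined by finitely many weak linear inequalities. So it contains $[\alpha]$. Clearing denominators and roots of unity gives $\alpha^q=\prod_j\beta_{l,j}^{n_j}$ for some integers $q\ge1$ and $n_j\ge0$. The $n_j$ are not all zero, since $|\alpha|<1$. The right side is an eigenvalue of $\prod_jB_j^{n_j}$, which proves part 2. \hfill$\Box$

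\bigskip
\noindent\textbf{Proof of Corollary \ref{LCT}} Fix $j\in J$. For large $n$ the map $g\psi_j^n$ is a contraction, and $\Phi=\Psi\cup\{g\psi_j^n\}$ has attractor $E$. Apply Theorem \ref{main} with $f$ the identity. The group $\GA$ is generated by $G$ and the $B_j$, so the first assertion follows.

Suppose that $B_j=B$ for all $j$. Choose $q_0\ge1$ with $G^{q_0},B^{q_0}\in\GA_0$. These two matrices commute. They are diagonalizable, since $(g_1,\dots,g_m)$ conjugates each of them to a restriction of a direct sum of powers of $B$.

Let $x$ be a common eigenvector, with eigenvalues $a$ and $b$ respectively, and choose $l$ with $g_lx\ne0$. There are integers $e,e'$ with $g_lG^{q_0}=B^eg_l$ and $g_lB^{q_0}=B^{e'}g_l$. Applying these to $x$ gives $a^{e'}=b^e$. Also $e'>0$, since $|b|<1$.

So for a suitable multiple $q$ of $q_0$, the matrix $G^q$ acts on each common eigenspace as an integer power of $B^{q_0}$. The exponent is determined by $|a|$ and $|b|$, so it is the same on conjugate eigenspaces. It is non-negative because the powers of $G$ are bounded: they map the bounded spanning set $E-E$ into itself. Grouping the eigenspaces by exponent gives the decomposition. \hfill$\Box$

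\section{Concluding remarks}

\begin{enumerate}
\item Some separation is necessary in Theorem \ref{main}, since a cube is self affine and contains a copy of every compact set. Our proof relies on the gaps provided by the SSC. It does not settle Conjecture \ref{conj} for totally disconnected sets with overlapping pieces.

\item Diagonalizability of the $B_j$ enters the proof of Theorem \ref{main} only through \eqref{stable}. We have not treated the case where the $B_j$ have non-trivial Jordan blocks and the $A_i$ do not commute.

\item If the $B_j$ do not commute, part 1 of Theorem \ref{main} can fail already for $F=E$. Does part 2 hold for every strongly separated self affine set $E$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem[Algom(2016)]{Algom} A. Algom. Affine embeddings of Cantor sets on the line. arXiv:1607.02849.

\bibitem[Algom(2017)]{AlgomPlane} A. Algom. Affine embeddings of Cantor sets in the plane. arXiv:1709.03906.

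\bibitem[Algom(2020)]{AlgomCarpets} A. Algom. Slicing theorems and rigidity phenomena for self-affine carpets. \emph{Proc. London Math. Soc.} 121, 2020.

\bibitem[Algom and Hochman(2016)]{AH} A. Algom and M. Hochman. Self embeddings of Bedford--McMullen carpets. arXiv:1607.07864.

\bibitem[Algom et~al.(2024)]{AHW} A. Algom, M. Hochman and M. Wu. New results on embeddings of self-similar sets via renormalization. arXiv:2410.19648.

\bibitem[Elekes et~al.(2010)]{EKM} M. Elekes, T. Keleti and A. M\'ath\'e. Self-similar and self-affine sets: measure of the intersection of two copies. \emph{Ergodic Theory Dynam. Systems} 30:399--440, 2010.

\bibitem[Feng et~al.(2014)]{FHR} D.-J. Feng, W. Huang and H. Rao. Affine embeddings and intersections of Cantor sets. arXiv:1406.5318.

\bibitem[Feng and Wang(2009)]{FW} D.-J. Feng and Y. Wang. On the structures of generating iterated function systems of Cantor sets. \emph{Adv. Math.} 222, 2009.

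\bibitem[Feng and Xiong(2018)]{FX} D.-J. Feng and Y. Xiong. Affine embeddings of Cantor sets and dimension of $\alpha\beta$-sets. \emph{Israel J. Math.} 226:805--826, 2018.

\bibitem[Hu et~al.(2026)]{HRX} D.-K. Hu, H.-J. Ruan and J.-C. Xiao. Positive-measure intersections of Bedford--McMullen carpets under similitudes. arXiv:2610.09277.

\bibitem[Kittle and Kogler(2026)]{KK} S. Kittle and C. Kogler. The exact overlaps conjecture for self-similar measures on the real line. arXiv:2610.10511.

\bibitem[OpenAI(2026)]{OpenAI} OpenAI. The entropy-rate dimension formula for self-similar measures on the line. Preprint, github.com/openai/math, 2026.

\bibitem[Shmerkin(2019)]{Shmerkin} P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions. \emph{Ann. of Math.} 189:319--391, 2019.

\bibitem[Shmerkin and Usuki(2026)]{SU} P. Shmerkin and S. Usuki. Markov-driven self-similar measures and non-homogeneous slicing. arXiv:2611.00962.

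\bibitem[Wu(2019)]{Wu} M. Wu. A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets. \emph{Ann. of Math.} 189:707--751, 2019.

\bibitem[Xiao(2024)]{Xiao} J.-C. Xiao. Self-embedding similitudes of Bedford--McMullen carpets with dependent ratios. arXiv:2412.02123.

\end{thebibliography}
\end{document}
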